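\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hr}{H_r}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\wL}{\omega_L}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}\quad}

\title[Infinitely many outgoing dipoles]{Infinitely many outgoing dipoles in the head-on collision of two Lamb dipoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

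\begin{document}
\begin{abstract}
We study what comes out of a symmetric head-on collision of vortex dipoles in a two-dimensional ideal fluid.
For every bounded vorticity of one sign in a quadrant or a half-plane, with finite mass and first moment, we prove a decomposition that holds at all large times.
The vorticity splits into at most countably many material clusters, which separate linearly in time, and a remainder whose energy tends to zero.
Each cluster contains a dipole and has a limiting energy, and these energies add up to the total energy.
We then prove that vorticity left behind by the dipoles cannot simply disperse: it always produces further dipoles.
Consequently, two Lamb dipoles at any initial separation give rise to infinitely many outgoing dipoles, with speeds and energies tending to zero, and the solution is not asymptotic to any finite sum of traveling waves, even in the energy norm.
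The same holds for all data whose support meets the axis of approach.
Finally, we show that the mass in a horizontal strip decays at least like \(t^{-1/3}\).
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and setting}
Two equal dipoles that meet head-on are observed to trade partners and to leave along the perpendicular axis \cite{vHF}.
For sufficiently concentrated vortices this picture is justified for all times in \cite{CJY}.
For Lamb dipoles there is no small parameter once the dipoles are close, and the rigorous theory is much less complete.
Min \cite{Min} controlled their approach up to the optimal distance.
Concerning later times, it is shown in \cite{Min} that the vorticity escapes from horizontal strips and does not converge in \(L^1\) to a single Lamb dipole.
This leaves open what the solution does look like.

Experience with dispersive equations suggests an answer: finitely many solitary waves, followed by radiation that spreads out.
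The main evidence for such a picture is due to Iftimie, Lopes Filho, and Nussenzveig Lopes \cite{ILN}, who considered nonnegative vorticity in a half-plane.
They \emph{assumed} that the rescaled vorticity \(t^2\omega(t,tx)\) has a weak limit, and deduced that the limit is a sum of Dirac masses, which can accumulate only at the origin.
Their result does not say whether the limit exists, where the energy goes, or whether infinitely many masses occur.

Our first aim is a description of the outgoing flow that needs no such assumption (Theorem~\ref{thm:res}).
Our second aim is to test the dispersive picture, and we find that it is wrong.
Finitely many dipoles are never followed by radiation (Theorem~\ref{thm:norad}).
On the other hand, a collision of Lamb dipoles always leaves some vorticity behind, since the particles on the axis of approach cannot turn the corner.
Hence the collision produces infinitely many outgoing dipoles (Theorem~\ref{thm:cascade}).
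We also obtain a rate for the escape from strips (Theorem~\ref{thm:rate}), which was asked for in \cite[Sec.~10]{Min}.

Let \(D\) be the quadrant \(Q:=\{x_1>0,\ x_2>0\}\) or the half-plane \(\Hr:=\{x_1>0\}\).
With \(\widetilde y:=(-y_1,y_2)\) and \(\overline y:=(y_1,-y_2)\), their Dirichlet Green functions are
\[
G_{\Hr}(x,y)=\frac1{2\pi}\log\frac{|x-\widetilde y|}{|x-y|},\qquad G_Q(x,y)=G_{\Hr}(x,y)-G_{\Hr}(x,\overline y).
\]
For a function \(f\) on \(D\), set \(\psi[f]:=\int_DG_D(\cdot,y)f(y)\,dy\) and
\[
u[f]:=(-\partial_2\psi[f],\partial_1\psi[f]),\qquad
E[f]:=\frac12\int_D|u[f]|^2\,dx=\frac12\int_Df\,\psi[f]\,dx .
\]
In terms of \(\rho:=-\omega\), the Euler equations in \(D\) are
\begin{equation}\label{eq:euler}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=u[\rho],\qquad\rho|_{t=0}=\rho_0,
\end{equation}
and we take initial data in
\[
\A(D):=\Bigl\{\rho_0\in(L^1\cap L^\infty)(D):\ \rho_0\ge0,\ \ \rho_0\not\equiv0,\ \ \int_D|x|\rho_0\,dx<\infty\Bigr\}.
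\]
By odd reflection, these are flows in the whole plane.
There is a unique global solution \cite{Yud,MB}, and \(\rho(t)=\rho_0\circ\X(t,\cdot)^{-1}\), where \(\X\) is the flow map.

In \(Q\), a dipole travels toward the origin along the horizontal axis and then upward along the vertical axis.
The head-on collision of two Lamb dipoles is the case
\begin{equation}\label{eq:lamb}
D=Q,\qquad\rho_0=\wL(\cdot-d\be_1),\qquad d>1,\qquad
\wL:=-\frac{2c_L}{J_0(c_L)}J_1(c_Lr)\sin\theta\,\one_{\{r<1\}},
\end{equation}
where \(c_L\) is the first positive zero of the Bessel function \(J_1\).

\subsection{Main results}
Extend \(\rho(t)\) by zero to \(\Hr\).
We call \(\Lambda\) an \emph{outgoing dipole with speed \(c\in\R\)} if \(\Lambda\not\equiv0\) and there are \(t_n\to\infty\) and \(h_n\in\R\) such that
\[
\rho(t_n,\cdot+h_n\be_2)\overset{*}{\rightharpoonup}\Lambda\quad\text{in }L^\infty(\Hr),\qquad h_n/t_n\to c .
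\]
Together with its mirror image, \(\Lambda\) is a pair of counter-rotating vortices.
It is not required to be a traveling wave, and its energy \(E[\Lambda]\) is computed in \(\Hr\).
The \emph{speed spectrum} \(\Sigma\) of the solution is the closure in \((0,\infty)\) of the set of positive speeds of outgoing dipoles.

Our first result applies to all data. Let \(\Pi(h,R):=\{x\in D:x_1<R,\ |x_2-h|<R\}\).

\begin{mainthm}\label{thm:res}
Let \(\rho_0\in\A(D)\). Then the following hold as \(t\to\infty\).
\begin{enumerate}
\item[(i)] Every outgoing dipole has positive speed.
The set \(\Sigma\) is nonempty and bounded, and for each \(c>0\) only finitely many of its connected components meet \([c,\infty)\).
Listed in decreasing order, the components \(\Sigma_1,\Sigma_2,\dots\) are points or compact intervals, except that the last one may have the form \((0,b]\).
\item[(ii)] \(D\) is the disjoint union of measurable sets \(A_j\), one for each component, and \(A_\infty\), such that
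\[
\dist\bigl(\X_2(t,z)/t,\Sigma_j\bigr)\to0\quad(z\in A_j),\qquad\X_2(t,z)/t\to0\quad(z\in A_\infty).
\]
\item[(iii)] Let \(\rho^j(t):=(\rho_0\one_{A_j})\circ\X(t,\cdot)^{-1}\), and define \(\rho^\infty\) in the same way. Then
\[
E[\rho^j(t)]\to E_j>0,\qquad E[\rho^\infty(t)]\to0,\qquad\sum_jE_j=E[\rho_0].
\]
\item[(iv)] For each \(j\) there are \(R_j,\mu_j>0\) and heights \(h_j(t)\) with \(\dist(h_j(t)/t,\Sigma_j)\to0\) such that
\[
\int_{\Pi(h_j(t),R_j)}\rho(t,x)\,dx\ge\mu_j\qquad\text{for all large }t.
\]
\item[(v)] The measures \(t^2\rho(t,tx)\,dx\) converge weakly if and only if each \(\Sigma_j\) is a point \(c_j\).
In that case the limit is \(m_\infty\delta_0+\sum_jm_j\delta_{c_j\be_2}\), where \(m_j:=\int_{A_j}\rho_0\,dx\), and \(t^{-1}\int_Dx_2\rho(t)\,dx\to\sum_jm_jc_j\).
\end{enumerate}
\end{mainthm}

The remainder \(\rho^\infty\) plays the role of radiation.
The next result shows that it can be present only in the company of arbitrarily slow dipoles.

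\begin{mainthm}\label{thm:norad}
Let \(\rho_0\in\A(D)\) and \(c\in(0,\infty)\setminus\Sigma\).
If the particles with \(\limsup_{t\to\infty}\X_2(t,z)/t<c\) carry positive mass, then there is an outgoing dipole with speed in \((0,c)\).
In particular, if \(\inf\Sigma>0\), then \(\rho^\infty\equiv0\).
\end{mainthm}

Our main result concerns the outcome of the collision.

\begin{mainthm}\label{thm:cascade}
Let \(\rho_0\in\A(D)\), and assume one of the following:
\begin{enumerate}
\item[(a)] \(D=Q\) and \(\supp\rho_0\) meets the horizontal axis, as it does in \eqref{eq:lamb};
\item[(b)] the set \(\{\rho_0>0\}\) has infinite measure.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(i)] There are outgoing dipoles \(\Lambda_k\), \(k\ge1\), with speeds \(c_k\searrow0\) and \(E[\Lambda_k]\to0\).
\item[(ii)] There are no finitely many profiles \(\Lambda^1,\dots,\Lambda^N\in\A(\Hr)\) and functions \(h^i(t)\) such that
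\[
\Bigl\|u(t)-\sum_{i=1}^Nu[\Lambda^i]\bigl(\cdot-h^i(t)\be_2\bigr)\Bigr\|_{L^2(D)}\to0\qquad\text{as }t\to\infty,
\]
where \(u[\Lambda^i]\) is the velocity in \(\Hr\).
\item[(iii)] Either \(\Sigma\) has infinitely many components, or it contains an interval \((0,b]\).
If \(t^2\rho(t,tx)\,dx\) converges weakly, then the first alternative holds and the limit has infinitely many atoms.
\end{enumerate}
\end{mainthm}

\begin{remark}[The two alternatives]
In the first alternative of (iii), Theorem~\ref{thm:res}(iv) shows that, for every \(N\), at least \(N\) dipoles are present at all large times, at mutual distances of order \(t\).
In the second, the outgoing dipoles realize a dense set of speeds in \((0,b]\), and the flow has no asymptotic velocity distribution.
We do not expect the second alternative to occur for \eqref{eq:lamb}, but we do not exclude it.
Thus the dipoles in (i) may be seen along different sequences of times.
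Statements (i) and (ii) are unconditional.
\end{remark}

\begin{remark}[Role of the hypotheses]
Some hypothesis is needed, since a single Lamb dipole traveling along \(\partial\Hr\) has \(\Sigma=\{1\}\).
Condition (a) holds for the odd-odd extension of any datum in \(\A(Q)\) that is \(C^1\) up to the boundary with \(\partial_2\rho_0\ne0\) at one point of the horizontal axis.
Condition (b) covers the Gaussian dipole \(x_1e^{-|x|^2}\) in \(\Hr\), and arbitrarily small perturbations of any traveling wave in \(\A(\Hr)\).
\end{remark}

Our last result is quantitative. Set \(M_1(t):=\int_Dx_1\rho(t,x)\,dx\).

\begin{mainthm}\label{thm:rate}
There is an absolute constant \(C\) such that, for every \(\rho_0\in\A(Q)\) and all \(t,L>0\),
\begin{equation}\label{eq:rate}
\int_{Q\cap\{x_2<L\}}\rho(t,x)\,dx\le C\Bigl(\frac{M_1(0)}{L}+\frac{L^2}{t}\Bigr).
\end{equation}
In particular, the mass below the height \((M_1(0)t)^{1/3}\) is at most \(2CM_1(0)^{2/3}t^{-1/3}\), and the mass below any height \(o(t^{1/2})\) tends to zero.
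\end{mainthm}

The bound \eqref{eq:rate} is invariant under both scalings of the Euler equations and does not involve \(\|\rho_0\|_{L^\infty}\).

\subsection{Related work}
\emph{Vortex scattering.}
The closest work is \cite{ILN}.
The mechanism behind its theorem, namely that a small amount of vorticity can only move slowly, reappears in Lemma~\ref{lem:barrier}.
Theorem~\ref{thm:res}(v) recovers the atomic structure found there, while parts (i)--(iv) hold without the convergence hypothesis.
The monotonicity of the first moments in the quadrant is due to Iftimie, Sideris, and Gamblin \cite{ISG}.
The proof of Theorem~\ref{thm:rate} uses symmetrized kernels with exponential weights, in the spirit of the confinement estimates of \cite{ISG,ILN}.

\emph{Stability and collisions of dipoles.}
The Lamb dipole is orbitally stable in the half-plane \cite{AC,ACJQ}, and so are suitable configurations of dipoles that move apart \cite{CJY,AJY}.
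A solution asymptotic to two concentrated pairs moving in opposite directions was constructed in \cite{DPMP}.
These results are perturbative.
The non-convergence theorem \cite[Thm.~5]{Min} concerns the \(L^1\) distance from one Lamb dipole and rests on an energy gap of size \(d^{-2}\).
Theorem~\ref{thm:cascade}(ii) has no explicit lower bound, but it allows any number of profiles of any shape, and it holds in a norm that ignores thin filaments.

\emph{Filamentation.}
Linear growth of tails behind dipoles was proved by Choi and Jeong \cite{CJ} and by Chen and Sun \cite{CS}.
The treatment of case (b) starts from a variant of the observation in \cite{CS} that sparse vorticity lags behind.
Theorem~\ref{thm:norad} concerns what such tails do afterward.

\emph{Dispersive equations.}
For the KdV equation, rapidly decaying data emit finitely many solitons \cite{ES}.
Almost monotone quantities localized by a moving line were introduced for generalized KdV equations by Martel and Merle \cite{MM}, and Proposition~\ref{prop:mono} adapts this idea.
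Detecting profiles by translated weak limits is the concentration-compactness method of Lions \cite{Li}.

\subsection{Notation}
\begin{itemize}
\item \emph{Norms and sets.} We write \(\|\cdot\|_q\) for the norm of \(L^q(D)\). Sets such as \(\{x_2<L\}\) are understood as subsets of \(\overline D\).
\item \emph{The solution.} We set \(m:=\|\rho_0\|_1\) and \(U:=\sup_{t,x}|u(t,x)|\), and \(v(t,z):=u_2(t,0,z)\) is the velocity on the vertical wall. Integrals in \(z\) are over the wall, that is, over \((0,\infty)\) if \(D=Q\) and over \(\R\) if \(D=\Hr\).
\item \emph{Constants.} In Lemma~\ref{lem:vel} and Section~\ref{sec:rate}, constants \(C\) are absolute. Elsewhere they may depend on \(\rho_0\), but not on \(t\).
\end{itemize}

\subsection{Key ingredients of the proofs}
\emph{Mass moves in one direction.}
On large scales, the flux of mass through a horizontal line is \(v^2/2\), which is nonnegative.
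A dipole cannot stay in a region without producing a definite flux there.
We deduce that no energy remains at zero speed (Proposition~\ref{prop:slow}).

\emph{Gaps in the spectrum are barriers.}
If \(c\notin\Sigma\), the fluid near the line \(x_2=ct\) is almost at rest.
Particles can then cross this line only from above, and the same is true of energy, up to an error \(O(t^{-3/2})\) caused by the pressure (Proposition~\ref{prop:mono}).

\emph{Mass forces energy.}
If the energy below a barrier tended to zero, it would therefore be \(O(t^{-3/2})\).
The vorticity there could then spread only over a length \(t^{1/4}\).
But a fixed mass in a region of this size has energy at least of order \(t^{-1/2}\).
This contradiction needs no lower bound on the mass, which is important because we know nothing about the size of what the collision leaves behind.

Section~\ref{sec:prelim} contains the basic estimates, and Section~\ref{sec:slow} treats the energy at small speeds.
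Theorem~\ref{thm:res} is proved in Section~\ref{sec:res}, Theorems~\ref{thm:norad} and~\ref{thm:cascade} in Section~\ref{sec:cascade}, and Theorem~\ref{thm:rate} in Section~\ref{sec:rate}.
Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We use the following standard facts \cite{Yud,MB}.
The map \(\X(t,\cdot)\) is an area-preserving homeomorphism of \(\overline D\) that preserves each boundary axis.
The velocity is bounded in \(C^{1/2}(\overline D)\), uniformly in time.
The Green function \(G_D\) is positive, so \(0\le f\le g\) implies \(E[f]\le E[g]\).

\subsection{Velocity estimates}
\begin{lemma}\label{lem:vel}
Let \(f\in(L^1\cap L^\infty)(D)\) with \(x_1f\in L^1(D)\). Then
\begin{equation}\label{eq:vel}
\|u[f]\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2},\qquad\|u[f]\|_{3/2}\le C\|f\|_1^{2/3}\|x_1f\|_1^{1/3}.
\end{equation}
If \(S\subset\overline D\) is at distance at least \(R\) from \(\{f\ne0\}\), then
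\begin{equation}\label{eq:far}
\|u[f]\|_{L^\infty(S)}\le C\|f\|_1/R,\qquad\|u[f]\|_{L^2(S)}\le C\|x_1f\|_1/R.
\end{equation}
\end{lemma}
\begin{proof}
We have \(|\nabla_xG_{\Hr}(x,y)|=y_1/(\pi|x-y||x-\widetilde y|)\) and \(|x-\widetilde y|\ge\max\{y_1,|x-y|\}\).
Since \(|x-\overline y|\ge|x-y|\) in \(Q\), it follows in both cases that
\[
|\nabla_xG_D(x,y)|\le\frac2\pi\min\Bigl\{\frac1{|x-y|},\frac{y_1}{|x-y|^2}\Bigr\}.
\]
The two \(L^\infty\) bounds follow from the first term.
As a function of \(x\), the right-hand side has \(L^{3/2}\) norm at most \(Cy_1^{1/3}\), and its \(L^2\) norm on \(\{|x-y|\ge R\}\) is at most \(Cy_1/R\).
The Minkowski and H\"older inequalities give the other two bounds.
\end{proof}

\subsection{Fluxes of mass and energy}
Let \(f\) be as in Lemma~\ref{lem:vel}, and write \(u=u[f]\) for the moment.
Then \(u\in H^1(D)\), \(\operatorname{div}u=0\), and \(f=\partial_2u_1-\partial_1u_2\). Hence
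\[
fu_2=\partial_2(u_1u_2)+\tfrac12\partial_1(u_1^2-u_2^2),\qquad
fu_1=-\partial_1(u_1u_2)+\tfrac12\partial_2(u_1^2-u_2^2).
\]
Let \(\Phi\in C^2(\R)\) have bounded first and second derivatives.
Since \(u\) is tangent to \(\partial D\), integration by parts gives
\begin{gather}
\int_D\Phi'(x_2)fu_2\,dx=\frac12\int\Phi'(z)u_2(0,z)^2\,dz-\int_D\Phi''(x_2)u_1u_2\,dx,\label{eq:static}\\
\int_Qfu_1\,dx=-\frac12\int_0^\infty u_1(x_1,0)^2\,dx_1\quad(D=Q),\qquad\int_{\Hr}fu_1\,dx=0\quad(D=\Hr).\label{eq:static1}
\end{gather}

We now return to the solution.
By \eqref{eq:static1}, \(M_1(t)\le M_1(0)\).
Hence \(u(t)\) is bounded in \(L^{3/2}\cap L^\infty\), and interpolation in \eqref{eq:vel} gives
\begin{equation}\label{eq:interp}
\int_S|u(t)|^2\,dx\le C\sup_S|u(t)|^{1/2}\quad(S\subset\overline D),\qquad
\|u[f]\|_2^2\le C\|f\|_1^{5/4}\quad(|f|\le\rho(t)).
\end{equation}
By \eqref{eq:static},
\begin{equation}\label{eq:mass}
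\Bigl|\frac d{dt}\int_D\Phi(x_2)\rho\,dx-\frac12\int\Phi'(z)v^2\,dz\Bigr|\le C\|\Phi''\|_{L^\infty}.
\end{equation}

Extended to \(\R^2\) by reflection, \(u\) is bounded in \(H^1\cap L^\infty\) and solves the Euler equations with pressure \(p=\sum_{i,j}\mathcal R_i\mathcal R_j(u_iu_j)\), where \(\mathcal R_i\) are the Riesz transforms.
In particular, \(\|p(t)\|_2\le C\) and \(\partial_tu\in L^\infty_tL^2_x\).
Thus, for bounded \(\varphi=\varphi(t,x_2)\) of class \(C^1\) with bounded derivatives,
\begin{equation}\label{eq:energy}
\frac d{dt}\int_D\varphi\frac{|u|^2}2\,dx=\int_D\Bigl(\partial_t\varphi\,\frac{|u|^2}2+\partial_2\varphi\Bigl(\frac{|u|^2}2+p\Bigr)u_2\Bigr)dx .
\end{equation}
Taking \(\varphi=1\) shows that \(E[\rho(t)]\) is conserved.

\subsection{Detecting a dipole}
\begin{lemma}\label{lem:detect}
The following hold, with constants independent of \(t\), \(x\), and \(h\).
\begin{enumerate}
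\item[(i)] For every \(\eta>0\) there are \(R,\mu>0\) such that \(|u(t,x)|\ge\eta\) implies
\[
\int_{\Pi(x_2,R)}\rho(t)\,dy\ge\mu\qquad\text{and}\qquad\int_{D\cap\{|y-x|<1\}}|u(t)|^2\,dy\ge\mu.
\]
\item[(ii)] For all \(R,\mu>0\) there is \(\kappa>0\) such that \(\int_{\Pi(h,R)}\rho(t)\,dy\ge\mu\), with \(h\ge0\) if \(D=Q\), implies \(v(t,z)\ge\kappa\) for \(z\in[h+R,h+2R]\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), split \(\rho(t)\) into its parts in \(\{|y_2-x_2|\ge R\}\), in the rest of \(\{y_1\ge R\}\), and in \(\Pi(x_2,R)\).
The second part has mass at most \(M_1(0)/R\), so Lemma~\ref{lem:vel} gives
\[
|u(t,x)|\le CR^{-1}+CR^{-1/2}+C\Bigl(\int_{\Pi(x_2,R)}\rho(t)\,dy\Bigr)^{1/2}.
\]
This proves the first bound. The second follows from the H\"older continuity of \(u\).

For (ii), we use
\[
v(t,z)=\frac1\pi\int_D\frac{y_1\,\vartheta(z,y)}{y_1^2+(z-y_2)^2}\rho(t,y)\,dy,\qquad
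\vartheta:=\begin{cases}1,&D=\Hr,\\[2pt]\dfrac{4zy_2}{y_1^2+(z-y_2)^2+4zy_2},&D=Q.\end{cases}
\]
For some \(r=r(R,\mu)>0\), a mass at least \(\mu/2\) lies in the part of \(\Pi(h,R)\) at distance at least \(r\) from \(\partial D\).
For such \(y\) and for \(z\in[h+R,h+2R]\), the kernel is bounded below in terms of \(r\) and \(R\).
\end{proof}

Combining the two parts, for every \(\eta>0\) we obtain \(R(\eta),\kappa(\eta)>0\) such that
\begin{equation}\label{eq:detect}
|u(t,x)|\ge\eta\quad\Longrightarrow\quad\int_{x_2}^{x_2+2R(\eta)}v(t,z)^2\,dz\ge\kappa(\eta).
\end{equation}

\section{Energy at small speeds}\label{sec:slow}

\begin{proposition}\label{prop:slow}
For every \(\rho_0\in\A(D)\),
\[
\lim_{c\searrow0}\,\limsup_{t\to\infty}\int_{\{x_2<ct\}}|u(t)|^2\,dx=0,\qquad
\lim_{c\searrow0}\,\limsup_{t\to\infty}\sup_{\{x_2<ct\}}|u(t)|=0 .
\]
\end{proposition}
\begin{proof}
The second limit follows from the first and Lemma~\ref{lem:detect}(i).
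For the first, fix a smooth nonincreasing \(\phi\) with \(\phi=1\) on \((-\infty,1]\) and \(\phi=0\) on \([2,\infty)\), and set
\[
e_L(s):=\int_D\phi(x_2/L)|u(s,x)|^2\,dx .
\]
Let \(\varepsilon>0\).
We shall choose \(\eta,\eta',N,c\), in this order.
Set \(K:=11m/\kappa(\eta)\) and \(\lambda:=2(4+UK)\), and require \(cK\lambda^N\le1\).
Throughout, \(t\) is large in terms of these parameters, and \(L\) is one of the heights \(L_j:=\lambda^jct\), \(0\le j<N\).
Thus \(ct\le L\le t/K\).

\step{Step 1. A recent time with little energy.}
Take \(\Phi\) with \(-1\le\Phi'\le0\), \(\Phi'=-1\) on \((-\infty,3L]\), \(\Phi=0\) on \([4L,\infty)\), and \(|\Phi''|\le C/L\).
Then \(0\le\Phi(z)\le4L+|z|\), and \eqref{eq:mass} gives
\[
\frac12\int_0^t\int_{\{z<3L\}}v^2\,dz\,ds\le\int_D\Phi(x_2)\rho_0\,dx+\frac{Ct}L\le5mL .
\]
By \eqref{eq:detect}, the times in \([0,t]\) at which \(\sup_{\{x_2\le2L\}}|u|\ge\eta\) form a set of measure at most \(10mL/\kappa(\eta)<KL\).
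Hence, by \eqref{eq:interp}, there is \(t'\in[t-KL,t]\) with
\begin{equation}\label{eq:quiet}
e_L(t')\le C\eta^{1/2}.
\end{equation}

\step{Step 2. A height with little mass flux.}
The strips \(\{L_j/2\le x_2<\lambda L_j/2\}\) are disjoint.
We choose \(L=L_j\) so that the corresponding strip contains a mass at most \(m/N\) at time \(t\), and we let \(t'\) be given by Step~1.
Now take a nondecreasing \(\Phi\) with \(\Phi=0\) on \((-\infty,L/2]\), \(\Phi=1\) on \([4L,\infty)\), \(\Phi'\ge1/(4L)\) on \([L,3L]\), and \(|\Phi''|\le C/L^2\).

If \(\Phi(\X_2(t,z))>\Phi(\X_2(t',z))\), then \(\X_2(t,z)>L/2\) and \(\X_2(t',z)<4L\).
Consequently \(\X_2(t,z)<(4+UK)L=\lambda L/2\), so the particle lies in the chosen strip at time \(t\).
Thus \(\int_D\Phi\rho\,dx\) increases by at most \(m/N\) on \([t',t]\), and \eqref{eq:mass} gives
\[
\frac1{8L}\int_{t'}^t\int_L^{3L}v^2\,dz\,ds\le\frac mN+\frac{CK}L .
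\]
By \eqref{eq:detect}, the times in \([t',t]\) at which \(\sup_{\{L\le x_2\le2L\}}|u|\ge\eta'\) form a set of measure at most \(8L(m/N+CK/L)/\kappa(\eta')\).

\step{Step 3. The energy flux.}
By \eqref{eq:energy}, the Cauchy--Schwarz inequality, and \eqref{eq:interp},
\[
|e_L'(s)|\le\frac CL\|u(s)\|_{L^2(\{L\le x_2\le2L\})}\le\frac CL\sup_{\{L\le x_2\le2L\}}|u(s)|^{1/4}.
\]
Integrating over \([t',t]\) and using \eqref{eq:quiet} and Step~2, we obtain
\[
\int_{\{x_2<ct\}}|u(t)|^2\,dx\le e_L(t)\le C\eta^{1/2}+CK(\eta')^{1/4}+\frac C{\kappa(\eta')}\Bigl(\frac mN+\frac K{ct}\Bigr).
\]
Choosing \(\eta,\eta',N,c\) in turn makes the right-hand side smaller than \(\varepsilon\) for all large \(t\).
\end{proof}

\section{Proof of Theorem~\ref{thm:res}}\label{sec:res}

\subsection{Barriers}
\begin{lemma}\label{lem:barrier}
Let \(0<a<b\) and \(\eta(t):=\sup_{\{at\le x_2\le bt\}}|u(t)|\).
\begin{enumerate}
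\item[(i)] If \([a,b]\cap\Sigma=\emptyset\), then \(\eta(t)\to0\).
\item[(ii)] If \(\limsup_{t\to\infty}\eta(t)<a\), then \((a,b)\cap\Sigma=\emptyset\).
Moreover, there is \(T\) such that every particle with \(\X_2(t_0,z)\le bt_0\) for some \(t_0\ge T\) satisfies \(\X_2(t,z)<at\) for all large \(t\).
\item[(iii)] If \((a,b)\cap\Sigma\ne\emptyset\), then for all \(a'<a\) and \(b'>b\),
\[
\limsup_{t\to\infty}\int_{\{a't\le x_2\le b't\}}\rho(t)\,dx\ge a^2/C,
\]
where \(C\) depends only on \(\|\rho_0\|_\infty\).
\end{enumerate}
\end{lemma}
\begin{proof}
If \(\eta(t)\not\to0\), then Lemma~\ref{lem:detect}(i) and weak compactness produce an outgoing dipole with speed in \([a,b]\).
This proves (i).

For (ii), choose \(T\) and \(\sigma>0\) such that \(\eta(t)\le a-\sigma\) for \(t\ge T\).
The function \(\xi(t):=\X_2(t,z)/t\) satisfies
\[
t\dot\xi=u_2-\xi\le-\sigma\qquad\text{whenever }t\ge T\text{ and }a\le\xi\le b .
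\]
So once \(\xi\le b\), it falls below \(a\) in finite time and never returns.
In particular, every particle eventually stays outside \(\{at\le x_2\le bt\}\).
By dominated convergence the mass of this strip tends to zero, and no outgoing dipole has speed in \((a,b)\).

For (iii), let \(\mu\) be the upper limit in question.
Lemma~\ref{lem:vel} gives \(\limsup\eta(t)\le C\mu^{1/2}\), whereas \(\limsup\eta(t)\ge a\) by (ii).
\end{proof}

For \(c\in(0,\infty)\setminus\Sigma\), define
\[
S(c):=\Bigl\{z\in D:\limsup_{t\to\infty}\X_2(t,z)/t<c\Bigr\},\qquad\rho_c(t):=(\rho_0\one_{S(c)})\circ\X(t,\cdot)^{-1}.
\]
Suppose that \(c\in[a,b]\) and \([a,b]\cap\Sigma=\emptyset\).
Applying Lemma~\ref{lem:barrier} to a slightly larger interval, we see that
\begin{equation}\label{eq:sides}
\X_2(t,z)<at\ \text{ for large }t\quad(z\in S(c)),\qquad\X_2(t,z)>bt\ \text{ for large }t\quad(z\notin S(c)).
\end{equation}
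In particular, \(S(c)\) is constant on each interval of \((0,\infty)\setminus\Sigma\).

\subsection{The energy below a barrier}
\begin{proposition}\label{prop:mono}
Let \(0<a<c<b\) and \([a,b]\cap\Sigma=\emptyset\). Then the limit
\[
\En(c):=\lim_{t\to\infty}\frac12\int_{\{x_2<ct\}}|u(t)|^2\,dx
\]
exists, and there is \(C\), which may depend on \(a\) and \(b\), such that
\begin{equation}\label{eq:mono}
\frac12\int_{\{x_2<at\}}|u(t)|^2\,dx\le\En(c)+Ct^{-3/2}\qquad\text{for all large }t.
\end{equation}
Moreover,
\begin{equation}\label{eq:decouple}
\bigl\|u[\rho_c(t)]-u(t)\one_{\{x_2<ct\}}\bigr\|_2\to0\qquad\text{as }t\to\infty.
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1. Almost monotonicity.}
Choose \(\chi\in C_c^\infty((a,b))\) with \(\int\chi^2=1\), and set
\[
\phi(\xi):=\int_\xi^\infty\chi^2,\qquad e(t):=\frac12\int_D\phi(x_2/t)|u(t,x)|^2\,dx .
\]
Define \(\chi_t\) on \(\R^2\) by \(\chi_t(x):=\chi(x_2/t)\) if \(D=\Hr\), and by \(\chi_t(x):=\chi(|x_2|/t)\) if \(D=Q\).
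By Lemma~\ref{lem:barrier}(i), \(|u|\le\eta(t)\to0\) on \(\supp\chi_t\).
Hence, for large \(t\), \eqref{eq:energy} gives
\begin{equation}\label{eq:edot}
t\,e'(t)=\int_D\chi_t^2\Bigl(\Bigl(\frac{x_2}t-u_2\Bigr)\frac{|u|^2}2-pu_2\Bigr)dx\ge\frac a4\|\chi_tu\|_2^2-\|\chi_tp\|_2\|\chi_tu\|_2 .
\end{equation}
To estimate the pressure, write
\[
\chi_tp=\sum_{i,j}\mathcal R_i\mathcal R_j(\chi_tu_iu_j)+\sum_{i,j}[\chi_t,\mathcal R_i\mathcal R_j](u_iu_j).
\]
The first sum has \(L^2\) norm at most \(C\eta(t)\|\chi_tu\|_2\).
Since \(|\chi_t(x)-\chi_t(y)|\le C(|x-y|/t)^{3/4}\), the second is bounded pointwise by
\[
Ct^{-3/4}\int_{\R^2}\frac{|u(t,y)|^2}{|x-y|^{5/4}}\,dy .
\]
By the Hardy--Littlewood--Sobolev inequality, this has \(L^2\) norm at most \(Ct^{-3/4}\||u|^2\|_{8/7}\le Ct^{-3/4}\).
Inserting these bounds in \eqref{eq:edot} and using Young's inequality, we find \(e'(t)\ge-Ct^{-5/2}\) for large \(t\).

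As \(e\) is bounded, it has a limit \(e(\infty)\), and \(e(t)\le e(\infty)+Ct^{-3/2}\).
By \eqref{eq:interp}, the energy in \(\{at\le x_2\le bt\}\) tends to zero.
Therefore \(\En(c)=e(\infty)\), and \eqref{eq:mono} follows.

\step{Step 2. Decoupling.}
Let \(f^-:=\rho(t)\one_{\{x_2<at\}}\) and \(f^+:=\rho(t)\one_{\{x_2>bt\}}\).
By \eqref{eq:sides} and dominated convergence, \(\rho_c-f^-\) and \(\rho-f^--f^+\) tend to zero in \(L^1\).
By \eqref{eq:interp}, their velocities tend to zero in \(L^2\).
Finally, \eqref{eq:far} shows that \(u[f^-]\one_{\{x_2\ge ct\}}\) and \(u[f^+]\one_{\{x_2<ct\}}\) are \(O(1/t)\) in \(L^2\).
This proves \eqref{eq:decouple}.
\end{proof}

By \eqref{eq:decouple}, \(\En(c)=\lim_{t\to\infty}E[\rho_c(t)]\).
Together with Proposition~\ref{prop:slow}, this gives
\begin{equation}\label{eq:En}
\begin{gathered}
\En\text{ is constant on each interval of }(0,\infty)\setminus\Sigma,\\
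\En(c_n)\to0\quad\text{whenever }c_n\notin\Sigma\text{ and }c_n\searrow0 .
\end{gathered}
\end{equation}

\subsection{The clusters}
\begin{proof}[Proof of Theorem~\ref{thm:res}]
\step{Proof of (i).}
Suppose that an outgoing dipole has speed \(c\le0\).
By Lemma~\ref{lem:detect}(ii), there are \(t_n\to\infty\) and points of height at most \(o(t_n)\) where \(|u(t_n)|\) is bounded below.
This contradicts Proposition~\ref{prop:slow}.

By Lemma~\ref{lem:barrier}(ii), \(\Sigma\subset(0,U]\).
For \(c>U\) we have \(S(c)=D\), so \(\En(c)=E[\rho_0]>0\), and \eqref{eq:En} shows that \(\Sigma\ne\emptyset\).

Let \(a<b\) lie outside \(\Sigma\), with \((a,b)\cap\Sigma\ne\emptyset\).
By \eqref{eq:sides} and Lemma~\ref{lem:barrier}(iii), with \(a'\) and \(b'\) close to \(a\) and \(b\), the set \(S(b)\setminus S(a)\) has mass at least \(a^2/C\).
Disjoint intervals \((a,b)\) give disjoint sets.
Hence at most \(1+Cm/c^2\) components meet \([c,\infty)\).
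The rest of (i) follows because \(\Sigma\) is closed in \((0,\infty)\).

\step{Proof of (ii).}
Fix \(a_0>U\).
For \(j\ge1\), choose \(a_j>0\) outside \(\Sigma\), below \(\Sigma_j\), and above \(\Sigma_{j+1}\) if the latter exists.
If \(\Sigma_j=(0,b]\), we instead set \(a_j:=-\infty\), \(S(a_j):=\emptyset\), and \(\En(a_j):=0\).
Define
\[
A_j:=S(a_{j-1})\setminus S(a_j),\qquad A_\infty:=\bigcap_jS(a_j).
\]
By Proposition~\ref{prop:slow}, \(\sup_{\{x_2\le0\}}|u(t)|\to0\), so every particle satisfies \(\liminf\X_2(t,z)/t\ge0\).
Now (ii) follows from \eqref{eq:sides}, applied to arbitrary compact intervals in the gaps of \(\Sigma\).

\step{Proof of (iii).}
Let \(B_j(t):=\{a_jt\le x_2<a_{j-1}t\}\).
By \eqref{eq:decouple}, \(\|u[\rho^j(t)]-u(t)\one_{B_j(t)}\|_2\to0\), and hence
\[
E[\rho^j(t)]\to E_j:=\En(a_{j-1})-\En(a_j).
\]
There is an outgoing dipole with speed in \(\Sigma_j\).
By Lemma~\ref{lem:detect}, the energy in \(B_j(t)\) is bounded below along a sequence of times, so \(E_j>0\).
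By \eqref{eq:En}, \(\En(a_j)\) vanishes for the last index, or tends to zero if there is no last index.
Thus \(\sum_jE_j=\En(a_0)=E[\rho_0]\).
Since \(\limsup E[\rho^\infty(t)]\le\En(a_j)\) for every \(j\), we also have \(E[\rho^\infty(t)]\to0\).

\step{Proof of (iv).}
The energy in \(B_j(t)\) tends to \(E_j>0\).
By \eqref{eq:interp}, for all large \(t\) there is a point of \(B_j(t)\) at which \(|u(t)|\) exceeds a fixed positive constant.
Let \(h_j(t)\) be its height, which is positive for large \(t\) by Proposition~\ref{prop:slow}.
Lemma~\ref{lem:detect}(i) gives \(R_j\) and \(\mu_j\).
Every limit point of \(h_j(t)/t\) is the speed of an outgoing dipole and lies in \([a_j,a_{j-1}]\), so it belongs to \(\Sigma_j\).

\step{Proof of (v).}
If each \(\Sigma_j\) is a point, the stated limits follow from (ii), the bound \(M_1(t)\le M_1(0)\), and dominated convergence.
Conversely, suppose that the rescaled measures converge, and let \(\nu\) be the projection of the limit onto the vertical axis.
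For \(c\in\Sigma\), apply Lemma~\ref{lem:barrier}(iii) and let \([a',b']\) shrink to \(c\).
This gives \(\nu(\{c\})\ge c^2/C\).
Hence \(\Sigma\) is countable, and each component is a point.
\end{proof}

\section{Proofs of Theorems~\ref{thm:norad} and~\ref{thm:cascade}}\label{sec:cascade}

\begin{proof}[Proof of Theorem~\ref{thm:norad}]
If no outgoing dipole has speed in \((0,c)\), then \(\En(c)=0\) by \eqref{eq:En}.
We assume that \(\En(c)=0\) and derive a contradiction.

Choose \(0<a<c<b\) with \([a,b]\cap\Sigma=\emptyset\).
By \eqref{eq:mono},
\begin{equation}\label{eq:small}
\|u(t)\|_{L^2(\{x_2<at\})}\le Ct^{-3/4}\qquad\text{for all large }t.
\end{equation}
By hypothesis and \eqref{eq:sides}, there are a time \(T\) and a bounded set \(S\subset S(c)\) of mass \(\mu>0\) such that \(\X_2(t,z)<at\) for all \(z\in S\) and \(t\ge T\).
We may assume that \eqref{eq:small} holds for \(t\ge T\).

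\step{Step 1. Confinement.}
By area preservation and the Cauchy--Schwarz inequality,
\[
\int_S|\X(t,z)-\X(T,z)|\,\rho_0(z)\,dz\le\int_T^t\|\rho_0\|_2\,\|u(s)\|_{L^2(\{x_2<as\})}\,ds\le Ct^{1/4}.
\]
Hence, for large \(t\), the rectangle \(\Pi:=\Pi(0,\ell)\) with \(\ell:=C_1t^{1/4}\) contains a mass at least \(\mu/2\).
Here \(C_1\) depends on \(\mu\) but not on \(t\).

\step{Step 2. A lower bound for the energy.}
For \(\sigma>0\), let \(\zeta:=\min\{1,\ell\dist(\cdot,\partial\Pi)/\sigma\}\) in \(\Pi\), and let \(\zeta:=0\) elsewhere.
The part of \(\Pi\) where \(\zeta<1\) has area at most \(C\sigma\).
We fix \(\sigma\), independently of \(t\), so small that this part contains a mass at most \(\mu/4\).
Then \(\|\nabla\zeta\|_2\le C\ell\).
Since \(-\Delta\psi[\rho]=\rho\), and since \(\Pi\subset\{x_2<at\}\) for large \(t\), \eqref{eq:small} gives
\[
\frac\mu4\le\int_D\rho(t)\zeta\,dx=\int_\Pi\nabla\psi[\rho(t)]\cdot\nabla\zeta\,dx\le C\ell\,t^{-3/4}\le Ct^{-1/2}.
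\]
This is false for large \(t\), which proves the first assertion.
For the second, apply the first with \(c<\inf\Sigma\), and note that \(A_\infty\subset S(c)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}]
\step{Step 1. Some vorticity is always left behind.}
Let \(c\in(0,\infty)\setminus\Sigma\). We claim that \(S(c)\) has positive mass.
Choose \(0<a<c<b\) with \([a,b]\cap\Sigma=\emptyset\).
By Lemma~\ref{lem:barrier}, it suffices to show that \(\{x_2\le bT\}\) contains a positive mass at time \(T\), for all large \(T\).

In case (a), let \(z_0\in\supp\rho_0\) lie on the horizontal axis.
Then \(\X_2(T,z_0)=0\).
By continuity, a neighborhood of \(z_0\) in \(\overline Q\) is mapped into \(\{x_2<bT\}\), and this neighborhood has positive mass.

In case (b), choose \(R\) so that \(S:=\{\rho_0>0\}\cap\{|z|<R\}\) has area \(|S|>2E[\rho_0]/b^2\).
If almost every particle of \(S\) were above the height \(bT>R\) at time \(T\), then
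\[
|S|(bT-R)^2\le\int_D|\X(T,z)-z|^2\,dz\le T\int_0^T\|u(s)\|_2^2\,ds=2E[\rho_0]T^2 ,
\]
which fails for large \(T\).
This proves the claim.

\step{Step 2. Proof of (i) and (iii).}
By Step~1 and Theorem~\ref{thm:norad}, \(\inf\Sigma=0\).
So there are outgoing dipoles \(\Lambda_k\) with speeds \(c_k\searrow0\), and (iii) follows from Theorem~\ref{thm:res}(i), (iii), and (v).

Let \(t_n,h_n\) be sequences defining \(\Lambda_k\), so that \(h_n\to\infty\).
Then \(u(t_n,\cdot+h_n\be_2)\to u[\Lambda_k]\) pointwise in \(\Hr\).
Indeed, the kernel \(\nabla_xG_{\Hr}\) is locally integrable, the vorticity at distance more than \(R\) contributes \(O(1/R)\), and the image across the horizontal axis contributes \(O(1/h_n)\).
By Fatou's lemma,
\[
E[\Lambda_k]\le\limsup_{t\to\infty}\frac12\int_{\{x_2<2c_kt\}}|u(t)|^2\,dx ,
\]
which tends to zero as \(k\to\infty\) by Proposition~\ref{prop:slow}.

\step{Step 3. Proof of (ii).}
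Suppose that such profiles exist, and let \(t_n,h_n\) define \(\Lambda_k\).
After passing to a subsequence, each \(h^i(t_n)-h_n\) converges or tends to \(\pm\infty\).
Taking the curl and passing to the limit in distributions, we find that \(\Lambda_k\) is a sum of vertical translates of some of the \(\Lambda^i\).
The sum is not empty because \(\Lambda_k\not\equiv0\).
Since the profiles are nonnegative, \(E[\Lambda_k]\ge\min_iE[\Lambda^i]>0\) for every \(k\), contrary to (i).
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

Let \(D=Q\) and fix \(L>0\).
For \(x,y\in Q\), write \(s_i:=x_i+y_i\) and \(d_i:=x_i-y_i\).
Differentiating \(G_Q\) gives
\[
\partial_{x_1}G_Q(x,y)=\frac{g(s_1)-g(d_1)}{2\pi},\qquad g(s):=\frac{4x_2y_2\,s}{(s^2+d_2^2)(s^2+s_2^2)} .
\]
Since \(4x_2y_2\le s_2^2\) and \(|d_2|\le s_2\), for \(s>0\) we have
\begin{equation}\label{eq:g}
0<g(s)\le\frac s{s^2+d_2^2},\qquad\frac1s-\frac{4s}{s^2+d_2^2}\le\frac{g'(s)}{g(s)}\le\frac1s .
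\end{equation}
Let \(w(z):=\min\{1,e^{1-z/L}\}\) and \(\Phi(z):=\int_z^\infty w\), so that \(Lw\le\Phi\le2Lw\) on \([0,\infty)\).
Set \(F(t):=\int_Q\Phi(x_2)\rho(t,x)\,dx\).
As \(g\) is odd, symmetrization gives
\begin{equation}\label{eq:Fdot}
\begin{gathered}
F'(t)=-\frac1{4\pi}\iint_{Q\times Q}\mathcal N(x,y)\rho(t,x)\rho(t,y)\,dx\,dy,\\
\mathcal N(x,y):=\bigl(w(x_2)+w(y_2)\bigr)g(s_1)-\bigl(w(x_2)-w(y_2)\bigr)g(d_1).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:kernel}
For all \(x\ne y\) in \(Q\), we have \(\mathcal N\ge-Cx_1y_1L^{-3}\).
If \(s_1\le L/4\) and \(|d_2|\le L\), then \(\mathcal N\ge\frac12(w(x_2)+w(y_2))g(s_1)\).
\end{lemma}
\begin{proof}
Since \(\log w\) is \(L^{-1}\)-Lipschitz,
\begin{equation}\label{eq:w}
|w(x_2)-w(y_2)|\le\bigl(w(x_2)+w(y_2)\bigr)\min\Bigl\{1,\frac{|d_2|}{2L}\Bigr\}.
\end{equation}

\step{Case 1. \(s_1\le L/4\).}
If \(|d_2|\ge\sqrt3\,s_1\), then \(g\) is increasing on \([0,s_1]\) by \eqref{eq:g}.
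Thus \(|g(d_1)|\le g(s_1)\), and both assertions follow from \eqref{eq:w}.
If \(s_2\le L\), then \(w(x_2)=w(y_2)\), and both assertions are clear.
In the remaining case, \(|d_2|<\sqrt3\,s_1\) and \(s_2>L\), so
\[
\frac{|d_2|}{2L}|g(d_1)|\le\frac{x_2y_2}{Ls_2^2},\qquad
g(s_1)\ge\frac{4x_2y_2s_1}{4s_1^2\cdot2s_2^2}\ge\frac{2x_2y_2}{Ls_2^2}.
\]
Again both assertions follow from \eqref{eq:w}.

\step{Case 2. \(s_1>L/4\).}
By symmetry we may assume that \(x_1\ge y_1\), so that \(x_1>L/8\).
If \(y_1\ge x_1/2\), then \eqref{eq:g} and \eqref{eq:w} give
\[
\mathcal N\ge-\frac{|d_1d_2|}{L(d_1^2+d_2^2)}\ge-\frac1{2L}\ge-\frac{Cx_1y_1}{L^3}.
\]
If \(y_1<x_1/2\), then \(d_1>x_1/2\). By \eqref{eq:g}, \(|g'(s)|\le3/s^2\), and hence
\[
\mathcal N\ge w(x_2)\bigl(g(s_1)-g(d_1)\bigr)\ge-\frac{24y_1}{x_1^2}\ge-\frac{Cx_1y_1}{L^3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Write \(M:=M_1(0)\) and \(Y:=F+M_1\).
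For \(k\ge0\), let \(f_k\) be the restriction of \(\rho(t)\) to the block \(\{x_1<L/8,\ kL\le x_2<(k+1)L\}\), and let \(\mu_k:=\|f_k\|_1\).
On this block, \(e^{-k}\le w\le e^{1-k}\).

\step{Step 1. The decrease of \(Y\).}
By symmetrization and \eqref{eq:static} with \(\Phi'=1\),
\[
\frac1{2\pi}\iint_{Q\times Q}g(s_1)f_k(x)f_k(y)\,dx\,dy=\int_Qf_k\,u_2[f_k]\,dx=\frac12\int_0^\infty|u[f_k](0,z)|^2\,dz .
\]
We use this identity and Lemma~\ref{lem:kernel} in \eqref{eq:Fdot}.
On the horizontal axis, the velocities generated by nonnegative functions all point to the left.
Hence \eqref{eq:static1} gives \(-M_1'\ge\frac12\sum_k\int_0^\infty|u[f_k](x_1,0)|^2\,dx_1\).
Adding the two estimates, we obtain
\begin{equation}\label{eq:Ydot}
-Y'(t)\ge\frac14\sum_{k\ge0}e^{-k}\int_{\partial Q}|u[f_k]|^2\,dS-\frac{CM^2}{L^3}.
\end{equation}

\step{Step 2. The boundary velocity controls the mass.}
The function
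\[
\zeta_k(y):=\frac{L(y_1+L)}{(y_1+L)^2+(y_2-kL)^2}
\]
is bounded and harmonic in \(Q\).
It is at least \(1/3\) on the \(k\)th block, and \(\int_{\partial Q}\zeta_k^2\,dS\le3L\).
On \(\partial Q\), the speed \(|u[f_k]|\) is the integral of \(f_k\) against the Poisson kernel of \(Q\).
The Poisson representation of \(\zeta_k\) therefore gives
\begin{equation}\label{eq:poisson}
\frac{\mu_k}3\le\int_Qf_k\zeta_k\,dy=\int_{\partial Q}|u[f_k]|\,\zeta_k\,dS\le\Bigl(3L\int_{\partial Q}|u[f_k]|^2\,dS\Bigr)^{1/2}.
\end{equation}

\step{Step 3. Conclusion.}
The mass of \(\{x_1\ge L/8\}\) is at most \(8M/L\). Hence
\[
Y\le CL\sum_ke^{-k}\mu_k+CM,\qquad Y^2\le CL^2\sum_ke^{-k}\mu_k^2+CM^2 .
\]
Together with \eqref{eq:Ydot} and \eqref{eq:poisson}, this yields
\[
L^3Y'\le-C^{-1}Y^2+CM^2 .
\]
Thus there is an absolute constant \(C_1\) such that \(Y'\le-Y^2/(C_1L^3)\) whenever \(Y\ge C_1M\).
It follows that \(Y(t)\le\max\{C_1M,\,C_1L^3/t\}\) for every \(t>0\).
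Since \(\Phi\ge L\) on \([0,L]\), this proves \eqref{eq:rate}.
The last two assertions follow by taking \(L=(Mt)^{1/3}\), and by taking \(L=\varepsilon t^{1/2}\) with \(\varepsilon\) arbitrary.
\end{proof}

\section{Open questions}\label{sec:open}

\emph{1. Asymptotic speeds.}
It is asked in \cite[Sec.~10]{Min} whether \(t^{-1}\int_Qx_2\rho(t)\,dx\) converges.
We do not settle this.
By Theorem~\ref{thm:res}(v), it suffices to show that \(\Sigma\) contains no interval, and this would also remove the second alternative in Theorem~\ref{thm:cascade}(iii).
The difficulty is that no known conservation law determines the mean speed of an unsteady cluster.

\emph{2. Radiation behind infinitely many dipoles.}
Theorem~\ref{thm:norad} allows \(\rho^\infty\not\equiv0\) when \(\Sigma\) has infinitely many components.
Does this ever happen, or does almost all of the vorticity always travel at positive speed?

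\emph{3. Sizes and rates for the Lamb pair.}
The proof of Theorem~\ref{thm:cascade} gives no lower bound for the energies \(E[\Lambda_k]\), and no information on their behavior as \(d\to\infty\).
We also do not know the exact rate of escape from strips for \eqref{eq:lamb}, for which Theorem~\ref{thm:rate} gives only an upper bound.

\end{document}
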